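# Kolmogorov's uniform limit problem in every dimension: the sharp rate on convex sets, and corrections of all orders without moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sum of $n$ independent copies of an arbitrary random vector in $\mathbb R^d$ is within $C_dn^{-2/3}$ of an infinitely divisible law, uniformly over all convex sets. The exponent is optimal. Arak obtained this rate for $d=1$ in 1981. For $d\ge2$ the best general bound was Presman's $C_dn^{-1/3}$, for orthants. We also extend the approximation to an Edgeworth-type expansion of any order, uniform over all distributions.

## 1. Introduction

Lam, Blanchet, Burch and Bazant [8] asked how to keep correcting the central limit theorem once the moments run out. For regularly varying densities on the line they found the first term beyond the Edgeworth series. It comes from the non-analytic part of the log-characteristic function, that is, from the large jumps. Gaussian fluctuations and large jumps are both described by infinitely divisible laws. The distribution-free form of the question is therefore Kolmogorov's problem [7]: how well can an arbitrary i.i.d. sum be approximated by an infinitely divisible law? We determine the optimal rate in every dimension and supply the further corrections.

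**Notation.** Products, powers and exponentials of finite signed measures are taken in the convolution sense, and $1=\delta_0$. The total variation norm is $\|\mu\|$, and $\check\mu$ is the reflection of $\mu$. Put
$$Y_x=\delta_x-1,\qquad [\mu]=\int Y_x\,\mu(dx),\qquad e(\nu)=\exp[\nu].$$
For $\nu\ge0$, $e(\nu)$ is the compound Poisson law with Lévy measure $\nu$. On $\mathbb R^d$, let $\|\mu\|_{\mathcal C}=\sup_K|\mu(K)|$, where $K$ ranges over convex Borel sets. Note that $\|\mu\mu'\|_{\mathcal C}\le\|\mu\|\,\|\mu'\|_{\mathcal C}$.

### Previous results

- For $d=1$, Kolmogorov [7] showed that the distribution function of any $F^n$ is uniformly within $Cn^{-1/5}$ of an infinitely divisible one. After improvements by Prokhorov, Meshalkin and Kolmogorov, Arak proved the upper bound $Cn^{-2/3}$ [1] and a matching lower bound [2]. The monograph [3] presents this work.
- For $d\ge2$ and arbitrary $F$, the best bound I know is Presman's $C_dn^{-1/3}$ for distribution functions, from 1973 [10].
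- For symmetric $F$, Zaitsev [14] proved that $F^n$ is within $C_dn^{-1/2}$ of both $F^{n+1}$ and $e(nF)$, again for distribution functions. Götze and Zaitsev [6] extended these and related bounds to polyhedra with a bounded number of faces. They posed the problem of extending them to all convex sets.
- On convex sets, Zaitsev [16] bounded $F^{n+1}-F^n$ with a constant depending on $F$. I know of no earlier proof that the $\|\cdot\|_{\mathcal C}$-distance from $F^n$ to the infinitely divisible laws tends to zero uniformly in $F$ when $d\ge2$.
- In total variation, the rate $n^{-2/3}$ holds for binomial laws (Presman [11]). For general $F$ there need be no convergence at all (Zaitsev [15]).

See [4] for a survey, including earlier compound Poisson expansions.

### New results

**Theorem 1.** For every $d$ there is $C_d$ such that, for every probability measure $F$ on $\mathbb R^d$ and every $n\ge1$, some shifted compound Poisson law $D$ satisfies
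$$\|F^n-D\|_{\mathcal C}\le C_d\,n^{-2/3}.$$

Arak's lower bound ([2]; [3, Ch. VIII]) states that for each $n$ some law $F$ on $\mathbb R$ has $F^n$ at Kolmogorov distance at least $cn^{-2/3}$ from every infinitely divisible law. Marginals of infinitely divisible laws are infinitely divisible. Hence, for every $d$,
$$c\,n^{-2/3}\le\sup_F\ \inf_{D\text{ inf. div.}}\|F^n-D\|_{\mathcal C}\le C_d\,n^{-2/3},$$
and the same holds for the distance between distribution functions.

To state the expansion, fix an order $k\ge1$ and define the truncated logarithm and exponential
$$\operatorname{Log}\mu=\sum_{l=1}^{10k}\frac{(-1)^{l-1}}{l}(\mu-1)^l,\qquad P_j(z)=\sum_{l=0}^{j-1}\frac{z^l}{l!}.$$
By *data* we mean points $a,x_1,\dots,x_r$, integers $0\le n_i\le n$, and a measure $\nu\ge0$ with $\|\nu\|\le1$. They define
$$D=\delta_{na+\sum n_ix_i}\,e(n\nu),\qquad \Delta=n\operatorname{Log}(F\delta_{-a})-\sum_i n_i\operatorname{Log}\delta_{x_i}-n[\nu].\tag{1}$$
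Thus $\Delta$ is a truncation of the formal difference $\log F^n-\log D$, as in Edgeworth's construction.

**Theorem 2.** For all $d,k$ there is $C=C(d,k)$ with the following property. For every probability measure $F$ on $\mathbb R^d$ and every $n$, there are data with $r\le C$ such that
$$\|F^n-D\,P_j(\Delta)\|_{\mathcal C}\le C\,n^{-2j/3},\qquad j=1,\dots,k.$$

No moment, tail or smoothness assumption is made. Theorem 1 is the case $k=1$.

**Theorem 3.** Let $F$ be a probability measure on a countable abelian group, with $\max_xF^n\{x\}\ge n^{-A}$. Then the conclusion of Theorem 2 holds in total variation, with $C=C(A,k)$. In particular, $F^n$ is within $C(A)n^{-2/3}$ of a shifted compound Poisson law in total variation.

The method also answers the question of Götze and Zaitsev for the two bounds quoted above. We do not treat their other inequalities.

**Theorem 4.** For every symmetric probability measure $F$ on $\mathbb R^d$,
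$$\|F^{n+1}-F^n\|_{\mathcal C}+\|F^n-e(nF)\|_{\mathcal C}\le C_d\,n^{-1/2}.$$

### Method and credits

The proofs are self-contained, so they include a new proof of Arak's upper bound. Sections 2–6 treat discrete laws with polynomially large concentration. Such a law behaves like one with boundedly many atoms plus rare jumps, and for that model we write down a Lévy measure explicitly. Section 7 shows that, when tested on convex sets, every law on $\mathbb R^d$ can be replaced by such a discrete law.

That large concentration forces additive structure is the inverse principle of Arak [3] and of Tao and Vu [13]. Our choice of a doubling scale is in the spirit of [12], and our dissociated sets follow [13]. Matching three cumulants with an integer shift goes back to work on the binomial law [9, 11]. Decoupling has been used for sets in convex position in [5].

All the theorems are trivial for bounded $n$ (take $r=0$ and $\nu=0$), so we assume throughout that $n$ is large.

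## 2. The discrete statement

Let $F$ be a probability measure with support $S$ in a countable abelian group $\Gamma$. Put $N=\lfloor n^{0.95}\rfloor$ and
$$R(j)=\|F^j\|_2^2=\sum_xF^j\{x\}^2 .$$
The sequence $R(j)$ is nonincreasing. In Sections 2–6 we assume, for some $A\ge1$,
$$R(N)\ge n^{-A}.\tag{H}$$
In these sections the positive constants $c,C,\eta$, and the threshold for $n$, depend only on $A$ and $k$.

**Proposition 5.** Under (H) there are data with $r\le C$ such that
$$\|F^n-DP_j(\Delta)\|\le Cn^{-2j/3}\qquad(1\le j\le k).$$
Moreover, $a\in S$, $a+x_i\in S$, the measure $\nu$ is carried by $S+S-S-S$, and $\nu\ge\eta F\delta_{-a}$.

Theorem 3 follows, since its hypothesis gives $R(N)\ge R(n)\ge n^{-2A}$.

We measure signed measures after smoothing by a power of $F$. Write $\mu=O_*(\varepsilon)$ if
$$\|\mu F^{\lfloor\gamma n\rfloor}\|\le C_\gamma\,\varepsilon\qquad\text{for every }\gamma\in(0,1],$$
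where $C_\gamma$ depends only on $\gamma,A,k$. These estimates can be added, averaged, and multiplied by measures of bounded norm. Their meaning does not change when $F$ is translated. Using $\gamma/2$ for each factor gives the product rule
$$O_*(\varepsilon)\,O_*(\varepsilon')=O_*(\varepsilon\varepsilon').$$
We apply this rule only to boundedly many factors.

Let $\tilde S_j$ denote the difference of two independent variables with law $F^j$. Then $\mathbb P(\tilde S_j=x)=\langle\delta_xF^j,F^j\rangle\le R(j)$, with equality at $x=0$.

## 3. Almost periods

**Lemma 6.** Let $\beta=\lceil100A\rceil$. There is a symmetric subadditive function $\rho:\Gamma\to[0,\infty)$ with $\rho(0)=0$ such that, writing $B_t=\{\rho\le t\}$:

(a) $\mathbb E\rho(\tilde S_1)^2\le Cn^{-0.94}$;

(b) $\#B_1\le Ct^{-2\beta}\,\#B_t<\infty$ for $0<t\le1$;

(c) $Y_x=O_*(\rho(x)+n^{-2})$ for all $x\in\Gamma$.

*Proof.* Let $m_0$ maximize $j^\beta R(j)$ over $1\le j\le N$. By (H), $m_0^\beta\ge N^\beta n^{-A}$. So $m=\lfloor m_0/2\rfloor$ satisfies $cn^{0.94}\le m\le N/2$, and
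$$R(j)\le(3m/j)^\beta R(2m)\qquad(1\le j\le N).\tag{2}$$
Define $\rho(x)=\|Y_xF^m\|_2/\|F^m\|_2$. This function is symmetric and subadditive, and
$$\rho(x)^2=2-2\,\mathbb P(\tilde S_m=x)/R(m).\tag{3}$$

(a) By Plancherel, $R(j)=\int|\hat F|^{2j}$, so the ratios $R(j+1)/R(j)$ are nondecreasing. By (2), $R(m)/R(\lfloor m/2\rfloor)\ge9^{-\beta}$. Hence $R(m+j)/R(m)\ge9^{-2\beta j/m}$. By (3), for some constant $C_1\ge1$,
$$\mathbb E\rho(\tilde S_j)^2=2-2R(m+j)/R(m)\le C_1j/m.\tag{4}$$
Taking $j=1$ proves (a).

(b) By (3), $\mathbb P(\tilde S_m=x)\ge R(m)/2$ on $B_1$. This gives the first of the two bounds
$$\#B_1\le2/R(m),\qquad \#B_t\ge ct^{2\beta}/R(m).\tag{5}$$
For the second, put $j=\lfloor t^2m/(2C_1)\rfloor$. If $j\ge1$, then (4) gives $\mathbb P(\tilde S_j\in B_t)\ge1/2$. Thus $\#B_t\ge1/(2R(j))$, and we apply (2). If $j=0$, then $t^{2\beta}\le Cm^{-\beta}\le Cn^{-A}\le CR(m)$, and $\#B_t\ge1$ suffices. This proves (5), and hence (b).

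(c) Put $\kappa=3^{-\beta}/2$, and let $y$ be the location of a largest atom of $F^{2m}$. By (2), $F^{2m}\{y\}\ge R(2m)\ge2\kappa R(m)$. By Cauchy–Schwarz,
$$|F^{2m}\{y+x\}-F^{2m}\{y\}|\le\|Y_{-x}F^m\|_2\,\|F^m\|_2=R(m)\rho(x).$$
Therefore $F^{2m}\ge\delta_yg$, where $g\{x\}=R(m)(\kappa-\rho(x))_+$. By (5),
$$\|g\|\ge\tfrac\kappa2R(m)\,\#B_{\kappa/2}\ge c,\qquad \|Y_xg\|\le2\,\#B_\kappa\,R(m)\rho(x)\le4\rho(x).$$
So $F^{2m}=c\pi+(1-c)\pi'$ for probability measures $\pi,\pi'$ with $\|Y_x\pi\|\le C\rho(x)$. In the expansion of the $q$-th power, every term but one contains a factor $\pi$. Thus
$$\|Y_xF^{2mq}\|\le C\rho(x)+2(1-c)^q.$$
Take $q=\lfloor\gamma n/(2m)\rfloor\ge\gamma n^{0.05}-1$. ∎

## 4. Boundedly many atoms plus rare jumps

**Lemma 7.** There is a probability measure
$$G=\sum_{i=0}^rp_i\delta_{x_i}+W_0$$
such that $F-G=O_*(n^{-2})$. Here $r\le C$, $p_i>0$, $x_i\in S$, $0\le W_0\le F$ and $\|W_0\|\le Cn^{-5/6}$.

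*Proof.* By Lemma 6(a), after a translation we may assume $\int\rho^2\,dF\le Cn^{-0.94}$. Put $\tau=n^{-1/20}$ and $L=\lfloor n^{1/40}\rfloor$. Let $W_0$ be the restriction of $F$ to $\Gamma\setminus B_\tau$. Then $\|W_0\|\le Cn^{-0.84}\le Cn^{-5/6}$.

We will find a linear space $E$ of signed measures, with $\dim E\le C$, and a map $\varphi:B_\tau\to E$ such that
$$\delta_x=\varphi(x)+O_*(n^{-2})\qquad(x\in B_\tau).\tag{6}$$
This suffices. By Carathéodory's theorem, some positive measure on at most $\dim E+1$ points of $S\cap B_\tau$ has the same mass and the same integral of $\varphi$ as $F-W_0$. By (6), it differs from $F-W_0$ by $O_*(n^{-2})$.

*Step 1: bounded rank.* Call $z_1,\dots,z_s\in B_\tau$ *dissociated* if $\rho(\sum a_iz_i)>n^{-2}$ for every nonzero integer vector $(a_i)$ with $|a_i|\le L$. Suppose there were such a tuple with $s=160\beta+1$. The sets $\sum a_iz_i+B_{n^{-2}/2}$, with $0\le a_i\le L$, would be disjoint subsets of $B_1$. Lemma 6(b) would give $n^{s/40}\le Cn^{4\beta}$, which is false for large $n$.

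So there is a maximal dissociated tuple $z_1,\dots,z_s$, possibly empty, with $s\le160\beta$. By maximality, every $x\in B_\tau$ satisfies a relation
$$a_0x=\sum_ia_iz_i+y,\qquad1\le a_0\le L,\quad|a_i|\le L,\quad\rho(y)\le n^{-2}.\tag{7}$$
Let $E$ be the span of all products of fewer than $80$ factors $Y_{\pm z_i}$, including the empty product.

*Step 2: Taylor expansion.* Let $y_1,\dots,y_M\in B_\tau$, with $M\le CL$. Expand $\prod(1+Y_{y_i})$, and group the index sets of size at least $80$ by their first $80$ elements:
$$\delta_{y_1+\dots+y_M}=\sum_{|J|<80}\prod_{i\in J}Y_{y_i}+\sum_{|J|=80}\prod_{i\in J}Y_{y_i}\prod_{i>\max J}\delta_{y_i}.\tag{8}$$
By Lemma 6(c), the last sum is $O_*((M\tau)^{80})=O_*(n^{-2})$.

For $0\le j<80$, (7) and Lemma 6(c) give $\delta_{ja_0x}=\delta_{j\sum a_iz_i}+O_*(n^{-2})$. Applying (8) with each $y_i$ among $\pm z_1,\dots,\pm z_s$, we get
$$\delta_{ja_0x}\in E+O_*(n^{-2})\qquad(0\le j<80).\tag{9}$$

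*Step 3: division by $a_0$.* Let $q(M)=\sum_{l<80}\binom MlY_x^l$, a polynomial in $M$ of degree less than $80$. By (8) with all $y_i=x$, we have $q(ja_0)=\delta_{ja_0x}+O_*(n^{-2})$ for $0\le j<80$. Lagrange interpolation gives
$$\delta_x=q(1)=\sum_{j=0}^{79}q(ja_0)\prod_{\substack{0\le i\le79\\ i\ne j}}\frac{1/a_0-i}{j-i}.$$
The coefficients are bounded by an absolute constant. So (9) implies (6). ∎

## 5. The Lévy measure

Order the atoms of $G$ so that $p_0=\max p_i$. Then $p_0\ge c$. We take $a$ to be the location of this atom, and translate $F$ and $G$ so that $a=x_0=0$. We claim that
$$Y_{\pm x_i}=O_*\big((np_i)^{-1/2}\big)\qquad(1\le i\le r).\tag{10}$$

Indeed, $G$ is a mixture containing $(1+\delta_{x_i})/2$ with weight $2p_i$. Unimodality of the binomial coefficients gives $\|Y_x((1+\delta_x)/2)^l\|\le C(l+1)^{-1/2}$. If $l$ is binomial with parameters $j$ and $2p_i$, then $\mathbb E(l+1)^{-1}\le(2p_i(j+1))^{-1}$. Hence $\|Y_{x_i}G^j\|\le C((j+1)p_i)^{-1/2}$. Finally,
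$$\|Y_{x_i}F^{2j}\|\le\|Y_{x_i}G^j\|+2j\,\|(F-G)F^j\|.$$
Taking $j=\lfloor\gamma n/2\rfloor$ and using $Y_{-x}=-\delta_{-x}Y_x$ proves (10).

Split the indices $i\ge1$ by setting
$$I_1=\{i:p_i>n^{-1/3}\},\qquad I_2=\{i:n^{-2/3}\le p_i\le n^{-1/3}\},\qquad I=I_1\cup I_2.$$

**Lemma 8.** There are numbers $b_i\in[0,1]\cap n^{-1}\mathbb Z$ for $i\in I$, and a measure $\nu\ge\eta F$ of mass at most $1$ carried by $S+S-S-S$, such that
$$\zeta:=\operatorname{Log}F-[\nu]-\sum_{i\in I}b_i\operatorname{Log}\delta_{x_i}=O_*(n^{-5/3}).$$

*Proof.* Write $\mu\equiv\mu'$ when $\mu-\mu'=O_*(n^{-5/3})$. Put
$$V=\sum_{I_2}p_i\delta_{x_i},\qquad W=W_0+\sum_{i\ge1,\ i\notin I}p_i\delta_{x_i},$$
$$u=\sum_{I_1}p_iY_{x_i},\qquad v=[V],\qquad w=[W].$$
Then $G=1+u+v+w$, $\|V\|\le Cn^{-1/3}$ and $\|W\|\le Cn^{-2/3}$. From (10), the bound on $\|W_0\|$, and the identity $Y_x+Y_{-x}=-Y_xY_{-x}$, we get
$$\begin{gathered}u=O_*(n^{-1/2}),\qquad v=O_*(n^{-2/3}),\qquad w=O_*(n^{-5/6}),\\ u+\check u=O_*(n^{-1}),\qquad v+\check v=O_*(n^{-1}).\end{gathered}\tag{11}$$
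In particular, $w^2$, all cubic monomials other than $u^3$, and all monomials of higher degree are $\equiv0$. Since $F\equiv G$,
$$\operatorname{Log}F\equiv\Big(u-\frac{u^2}2+\frac{u^3}3\Big)+v\Big(1-u-\frac v2\Big)+w(1-u-v).\tag{12}$$

*Step 1: the last two terms of (12).* The measures $U_1=1+\check u+\check v/2$ and $U_2=1+\check u+\check v$ are probability measures, and both dominate $p_0\delta_0$. By (11), the last two terms of (12) together are $\equiv vU_1+wU_2$. Moreover,
$$\begin{aligned}vU_1+wU_2&=[VU_1+WU_2]-\|V\|(U_1-1)-\|W\|(U_2-1)\\&=[VU_1+WU_2]-\sum_{I}c_iY_{-x_i},\end{aligned}\tag{13}$$
where $0\le c_i\le Cn^{-1/3}p_i$.

*Step 2: the first term of (12).* Put $u_2=\sum_{I_1}p_iY_{2x_i}$ and $Q=(1+u_2)(1+\check u)^2$. Then $Q$ is a probability measure, and
$$[Q]=u_2+2\check u+\check u(2u_2+\check u)+u_2\check u^2.$$
The identities $Y_{2x}=2Y_x+Y_x^2$ and $Y_{-x}=-Y_x+Y_x^2-\delta_{-x}Y_x^3$ give $u_2=2u+s$ and $\check u=-u+s+t$, where
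$$s=\sum_{I_1}p_iY_{x_i}^2=O_*(n^{-1}),\qquad t=-\sum_{I_1}p_i\delta_{-x_i}Y_{x_i}^3=O_*(n^{-4/3}).$$
Hence $\check u(2u_2+\check u)=(-u+s+t)(3u+3s+t)\equiv-3u^2$, and $u_2\check u^2\equiv2u^3$. It follows that
$$u-\frac{u^2}2+\frac{u^3}3\equiv\frac16[Q]+\sum_{I_1}p_iZ_i,\qquad Z_i:=Y_{x_i}-\frac13Y_{-x_i}-\frac16Y_{2x_i}.\tag{14}$$
The same identities show that $Z_i=Y_{x_i}-\frac12Y_{x_i}^2+\frac13Y_{x_i}^3-\frac13\delta_{-x_i}Y_{x_i}^4$. So for all $i\in I$,
$$Z_i-\operatorname{Log}\delta_{x_i}=O_*\big((np_i)^{-2}\big).\tag{15}$$

*Step 3: positivity and integrality.* Choose $b_i\in n^{-1}\mathbb Z$ and $\theta_i$ as follows.

- For $i\in I_1$, choose $b_i$ so that $\theta_i:=p_i-b_i$ lies in $[p_0^2p_i/4,\ p_0^2p_i/2]$. This interval is longer than $1/n$.
- For $i\in I_2$, put $b_i=\lceil3nc_i\rceil/n$ and $\theta_i=-b_i$. Since $1/n\le n^{-1/3}p_i$, we have $b_i\le Cn^{-1/3}p_i$.

In both cases $0\le b_i\le1$ and $b_i\le Cn^{1/3}p_i^2$. By (15), therefore, $b_iZ_i\equiv b_i\operatorname{Log}\delta_{x_i}$. Define
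$$\nu_0=\frac16Q+VU_1+WU_2-\sum_Ic_i\delta_{-x_i}+\sum_I\theta_i\Big(\delta_{x_i}-\frac13\delta_{-x_i}-\frac16\delta_{2x_i}\Big).$$
By (12)–(14),
$$\operatorname{Log}F\equiv[\nu_0]+\sum_Ib_iZ_i\equiv[\nu_0]+\sum_Ib_i\operatorname{Log}\delta_{x_i}.$$

To see that $\nu_0$ is positive, use
$$Q\ge p_0^3\delta_0+p_0^2\sum_{I_1}p_i(\delta_{2x_i}+2\delta_{-x_i}),\qquad VU_1+WU_2\ge p_0(V+W).$$
These show that $\nu_0$ dominates $\frac16p_0^3\delta_0+p_0W$ plus a sum over $i\in I$ of point masses with the following coefficients.

| | $\delta_{x_i}$ | $\delta_{-x_i}$ | $\delta_{2x_i}$ |
|---|---|---|---|
| $i\in I_1$ | $\theta_i$ | $(p_0^2p_i-\theta_i)/3-c_i$ | $(p_0^2p_i-\theta_i)/6$ |
| $i\in I_2$ | $p_0p_i-b_i$ | $b_i/3-c_i$ | $b_i/6$ |

For large $n$ all these coefficients are nonnegative, and those of $\delta_{x_i}$ are at least $p_0^2p_i/4$. Coincidences among the points do not affect the inequality. Thus $\nu_0\ge\frac16p_0^2G\ge\eta G$ for a constant $\eta>0$. Also $\|\nu_0\|\le\frac16+\frac14+Cn^{-1/3}\le1$.

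Finally, put $\nu=\nu_0+\eta(F-G)$. Then $\nu\ge\eta F$, $\|\nu\|=\|\nu_0\|$ and $[\nu]\equiv[\nu_0]$. The claim about the support follows from the formulas, since $0\in S$. ∎

## 6. Proof of Proposition 5

Keep $a=0$. Use the points $x_i$ with $i\in I$, the integers $n_i=nb_i$, and the measure $\nu$ of Lemma 8. Then $\Delta=n\zeta$ and $\|\zeta\|\le C$. Write $\ell_i=\operatorname{Log}\delta_{x_i}$.

The entire function $\exp(\operatorname{Log}(1+z))-(1+z)$ is divisible by $z^{10k}$. The measures $F-1$ and $Y_{x_i}$, $i\in I$, have norm at most $2$ and are $O_*(n^{-1/6})$. Hence
$$F=e^{\operatorname{Log}F}+O_*(n^{-5k/3}),\qquad\delta_{x_i}e^{-\ell_i}=1+O_*(n^{-5k/3}).\tag{16}$$

For $0\le l\le n$ define
$$\Lambda_l=\prod_{i\in I}\delta_{\lfloor lb_i\rfloor x_i}\exp\big((lb_i-\lfloor lb_i\rfloor)\ell_i\big).$$
Then $\|\Lambda_l\|\le C$, $\Lambda_0=1$ and $\Lambda_n=\delta_{\sum n_ix_i}$. The measure $\Lambda_{l+1}$ equals $\Lambda_l\exp(\sum b_i\ell_i)$ times at most $r$ factors $\delta_{x_i}e^{-\ell_i}$. So (16) gives
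$$F\Lambda_l=\Lambda_{l+1}\,e(\nu)\,e^\zeta+O_*(n^{-5k/3}).\tag{17}$$

Fix $1\le j\le k$. We have $P_j(l\zeta)=O_*(1)$ for $l\le n$. Differentiating $e^{(1-s)\zeta}P_j((l+s)\zeta)$ in $s$ gives
$$e^\zeta P_j(l\zeta)-P_j((l+1)\zeta)=\zeta^j\int_0^1e^{(1-s)\zeta}\frac{(l+s)^{j-1}}{(j-1)!}\,ds=O_*(n^{-1-2j/3}).$$
Combine this with (17). Since $5k/3\ge1+2j/3$,
$$T_l:=F\Lambda_lP_j(l\zeta)-e(\nu)\Lambda_{l+1}P_j((l+1)\zeta)=O_*(n^{-1-2j/3}).$$
Also $\|T_l\|\le Cn^k$. By telescoping,
$$F^n-DP_j(\Delta)=\sum_{l=0}^{n-1}F^{n-l-1}e(l\nu)\,T_l.$$

Since $\nu\ge\eta F$, the law $F^{n-l-1}e(l\nu)$ is a probability measure convolved with $\mathbb E\,F^{n-l-1+\Pi}$, where $\Pi$ is Poisson with mean $\eta l$. The exponent $n-l-1+\Pi$ is at least $\eta n/4$, except with probability at most $e^{-cn}$. For $l\le n/2$ this is immediate, and for $l>n/2$ it is the Poisson lower tail bound. Each term of the sum therefore has norm at most $Cn^{-1-2j/3}+Cn^ke^{-cn}$. Summing over $l$ proves the proposition. ∎

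## 7. From convex sets to a lattice

From now on, constants depend only on $d$ and $k$.

**Lemma 9.** Let $F$ have a bounded density and be supported in the ball $\{|x|\le L\}$ of $\mathbb R^d$. There is a probability measure $F_\circ$ on a lattice, supported in $\{|x|\le2L\}$, which satisfies (H) with $A=A(d,k)$, and for which
$$\|F^{j+l}-F^jF_\circ^l\|_{\mathcal C}\le Cn^{-2k}\quad\text{whenever }(d+1)N\le j+l\le2n.\tag{18}$$
If $F$ is symmetric, so is $F_\circ$.

*Proof.* *Step 1: coordinates.* Put $\alpha=n^{-k2^{d+2}}$ and
$$T=\{t\in\mathbb R^d:\ \mathbb P(|t\cdot\tilde S_N|\le1)\ge\alpha\}.$$
This set is closed by Fatou's lemma. It is bounded because $\tilde S_N$ has bounded density and bounded support. It contains the ball of radius $1/(2NL)$.

Choose $t_1,\dots,t_d\in T$ maximizing $|\det(t_1,\dots,t_d)|$. By Cramer's rule, every $t\in T$ equals $\sum c_it_i$ with $|c_i|\le1$. Until Step 5 we use the coordinates $(t_i\cdot x)_{i\le d}$ and their Euclidean structure. In these coordinates, $T$ contains the standard basis vectors $e_i$ and lies in $[-1,1]^d$. So, with $h=1/(2\sqrt d)$,
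$$\mathbb P(|\theta\cdot\tilde S_N|\le h)<\alpha\quad\text{for every unit vector }\theta.\tag{19}$$

*Step 2: convex boundaries.* For a convex set $K$, let $K^*=\{x:\operatorname{dist}(x,\partial K)\le h/3\}$. We claim that
$$F^j(K^*)\le Cn^{-2k}\qquad\text{for }j\ge(d+1)N.\tag{20}$$
Since translates of convex sets are convex, we may assume $j=(d+1)N$.

Let $\xi_i^0,\xi_i^1$, $0\le i\le d$, be independent with law $F^N$. For $\omega\in\{0,1\}^{d+1}$ put $z_\omega=\sum_i\xi_i^{\omega_i}$. Applying Cauchy–Schwarz once in each variable gives
$$F^j(K^*)^{2^{d+1}}\le\mathbb P(z_\omega\in K^*\text{ for all }\omega).\tag{21}$$
Put $v_i=\xi_i^1-\xi_i^0$. By (19), outside an event of probability at most $C\alpha$, each $v_i$ is at distance more than $h$ from the span of any $d-1$ of the others. We show that in this case the $z_\omega$ cannot all lie in $K^*$. Together with (21), this proves (20).

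Any $d$ of the $v_i$ are linearly independent. So there is a relation $\sum_{i=0}^d\lambda_iv_i=0$ with all $\lambda_i\ne0$. Exchanging $\xi_i^0$ and $\xi_i^1$ changes the sign of $v_i$ and permutes the $z_\omega$. We may therefore assume that all $\lambda_i>0$.

The convex hull of the $z_\omega$ is $z_0+\mathcal Z$, where $z_0=\sum\xi_i^0$ and $\mathcal Z$ is the Minkowski sum of the segments from $0$ to $v_i$. Each facet of $\mathcal Z$ is parallel to $d-1$ of the $v_i$. Let $\theta$ be its outer unit normal. The two remaining vectors satisfy $\lambda_i\,\theta\cdot v_i+\lambda_l\,\theta\cdot v_l=0$, and both inner products exceed $h$ in absolute value. One of them is positive, so $\max_{z\in\mathcal Z}\theta\cdot z>h$. This holds for every facet, so $\mathcal Z$ contains the ball of radius $h$ about $0$.

Suppose all $z_\omega$ lie in $K^*$. Choose $b\in\partial K$ with $|b-z_0|\le h/3$, and a supporting outer unit normal $\theta$ to $K$ at $b$. Every $x\in K^*$ satisfies
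$$\theta\cdot x\le\theta\cdot b+h/3\le\theta\cdot z_0+2h/3.$$
The same inequality then holds on $z_0+\mathcal Z$. But this set contains $z_0+h\theta$, a contradiction.

*Step 3: rounding.* Put $\sigma=1/(12dn)$. Let $F_\circ$ be the image of $F$ when each coordinate is rounded toward zero to a multiple of $\sigma$. This preserves symmetry. Rounding up to $2n$ summands moves their sum by at most $2n\sigma\sqrt d=h/3$. This can change membership in $K$ only if the original sum lies in $K^*$. So (20) gives (18).

*Step 4: condition (H).* Let $\tilde S_N^\circ$ be the rounded version of $\tilde S_N$. Since $e_i\in T$, its $i$-th coordinate lies in $[-2,2]$ with probability at least $\alpha$. The most likely value of that coordinate is $0$, so it vanishes with probability at least $\alpha/(49dn)\ge n^{-A_0}$, where $A_0=k2^{d+2}+2$.

Identify the lattice with $\mathbb Z^d$, and let $\phi=|\hat F_\circ|^2$ on the torus $\mathbb T^d$ with normalized measure. We have shown that $\int_{\mathbb T}\phi(se_i)^N\,ds\ge n^{-A_0}$. Hence the set
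$$E_i=\{s\in\mathbb T:\phi(se_i)^N\ge n^{-A_0}/2\}$$
has measure at least $n^{-A_0}/2$. On it, $1-\phi(se_i)\le C\log n/N$.

The function $\sqrt{1-\phi(t)}=2^{-1/2}\|e^{\mathrm i t\cdot\tilde S_1^\circ}-1\|_{L^2}$ is subadditive. So on $E_1\times\dots\times E_d$ we have $1-\phi\le Cd^2\log n/N$, and therefore $\phi^N\ge n^{-C}$. It follows that $\|F_\circ^N\|_2^2=\int\phi^N\ge n^{-A}$ for some $A=A(d,k)$.

*Step 5: the support.* Return to the original coordinates. A rounding error $y$ satisfies $|t_i\cdot y|\le\sigma$ for each $i$, and so $|t\cdot y|\le d\sigma$ for all $t\in T$. Since $T$ contains the ball of radius $1/(2NL)$, we get $|y|\le2NLd\sigma\le L$. ∎

## 8. Proof of Theorems 1 and 2

*Laws with bounded density and bounded support.* Apply Proposition 5 to the law $F_\circ$ of Lemma 9. We obtain data, and measures $D,\Delta_\circ$, with
$$\|F_\circ^n-DP_j(\Delta_\circ)\|\le Cn^{-2j/3}.$$
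By (18), $\|F^n-F_\circ^n\|_{\mathcal C}\le Cn^{-2k}$.

Define $\Delta$ by (1), using $F$ and the same data. Then $P_j(\Delta)-P_j(\Delta_\circ)=(F-F_\circ)\mu$ for a signed measure $\mu$ with $\|\mu\|\le Cn^k$. Two applications of (18) give
$$\|(F-F_\circ)F_\circ^{(d+1)N}\|_{\mathcal C}\le Cn^{-2k}.$$
Since $\nu\ge\eta F_\circ\delta_{-a}$, the law $D$ has $F_\circ^{(d+1)N}$ as a convolution factor, apart from a part of mass at most $e^{-cn}$. Hence $\|D(F-F_\circ)\mu\|_{\mathcal C}\le Cn^{-k}$. Altogether,
$$\|F^n-DP_j(\Delta)\|_{\mathcal C}\le Cn^{-2j/3}\qquad(1\le j\le k).\tag{22}$$
If $F$ is supported in the ball of radius $L$, then $a$, the $x_i$ and the support of $\nu$ lie in the ball of radius $8L$.

*Laws with bounded support.* Fix $n$. Let $F_l$ be $F$ convolved with the uniform law on the ball of radius $1/l$. The data for the $F_l$ lie in a fixed ball. Along a subsequence, $r$ and the $n_i$ are constant, $a$ and the $x_i$ converge, and $\nu$ converges weakly. Use the limiting data for $F$.

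The signed measure in (22) is a finite linear combination of convolutions of positive measures. Along the subsequence the coefficients converge, and each convolution converges weakly. So the bound in (22) passes to the limit on every convex set whose boundary is null for the finitely many limiting measures.

If $K$ is compact and convex, its closed $\varepsilon$-neighbourhood has this property for all but countably many $\varepsilon>0$. Letting $\varepsilon\downarrow0$ gives the bound for $K$. Inner regularity then gives it for every convex Borel set, because the convex hull of a compact subset is again a compact subset.

*Arbitrary laws.* With the data fixed, replacing $F$ by another law $F'$ changes $F^n-DP_j(\Delta)$ by at most $Cn^k\|F-F'\|$ in norm. Let $F'$ be $F$ conditioned on a ball so large that $\|F-F'\|\le n^{-2k}$, and use the data for $F'$. This proves Theorem 2, and with it Theorem 1. ∎

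## 9. Proof of Theorem 4

The truncation and smoothing in Section 8 preserve symmetry, and the same limiting argument applies. So we may assume that $F$ has bounded density and bounded support. Write $e(nF)=\mathbb E\,F^\Pi$, where $\Pi$ is Poisson with mean $n$. By (18) and the Poisson tail bounds, we may replace $F$ by $F_\circ$. Thus assume that $F$ is a symmetric lattice law satisfying (H).

Let $a$ be the centre chosen in Section 5, and put $z=F\delta_{-a}-1$. Then $\check z=F\delta_a-1$. Since $F$ is symmetric, $O_*$ estimates are invariant under reflection. Lemma 7 and (11) give
$$z,\ \check z=O_*(n^{-1/2}),\qquad z+\check z=O_*(n^{-5/6}).$$
Therefore
$$(\delta_a-\delta_{-a})F=\check z-z=O_*(n^{-1/2}),\qquad F^2-1=z+\check z+z\check z=O_*(n^{-5/6}).\tag{23}$$

Let $j\ge n/2$. We claim that $\|Y_aF^j\|_{\mathcal C}\le\|Y_{2a}F^j\|$. We may assume $a\ne0$. A convex set $K$ meets each coset of $\mathbb Za$ in a set of consecutive points. By telescoping, that coset contributes to $Y_aF^j(K)$, in absolute value, at most the largest atom of $F^j$ in the coset. This atom is at most the variation of $Y_{2a}F^j$ on the coset, because the atoms tend to zero along it. Summing over cosets proves the claim.

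By (23), $\|Y_{2a}F^j\|\le Cn^{-1/2}$. Since $F-1=\delta_az+Y_a$, we obtain
$$\|F^{j+1}-F^j\|_{\mathcal C}\le Cn^{-1/2}\qquad(j\ge n/2).\tag{24}$$
This gives the first bound of the theorem.

For the second, put $l=\lfloor(\Pi-n)/2\rfloor$. Then $|\mathbb El|\le1$ and $\mathbb El^2\le Cn$. The event $|l|>n/4$ has exponentially small probability and makes an exponentially small contribution to $\mathbb E|l|$. When $|l|\le n/4$, (24) gives $\|F^\Pi-F^{n+2l}\|_{\mathcal C}\le Cn^{-1/2}$. Summing second differences and using (23) gives
$$\|F^{n+2l}-F^n-l(F^2-1)F^n\|\le l^2\,\|(F^2-1)^2F^{\lfloor n/2\rfloor}\|\le Cl^2n^{-5/3}.$$
Taking expectations, we conclude that
$$\|e(nF)-F^n\|_{\mathcal C}\le C\big(n^{-1/2}+n^{-5/6}+n^{-2/3}\big)\le Cn^{-1/2}.\qquad∎$$

## References

1. T. V. Arak, On the rate of convergence in Kolmogorov's uniform limit theorem I, II. *Theory Probab. Appl.* 26 (1981–82).
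2. T. V. Arak, An improvement of the lower bound for the rate of convergence in Kolmogorov's uniform limit theorem. *Theory Probab. Appl.* 27 (1983), 826–832.
3. T. V. Arak and A. Yu. Zaitsev, *Uniform limit theorems for sums of independent random variables.* Proc. Steklov Inst. Math. 174 (1988).
4. V. Čekanavičius and S. Y. Novak, Compound Poisson approximation. *Probab. Surveys* 19 (2022), 271–350.
5. J. Fox, M. Kwan and H. Spink, Geometric and o-minimal Littlewood–Offord problems. *Ann. Probab.* 51 (2023).
6. F. Götze and A. Yu. Zaitsev, Estimates for the closeness of convolutions of probability distributions on convex polyhedra, arXiv:1812.07473; Convergence to infinite-dimensional compound Poisson distributions on convex polyhedra, arXiv:2109.11845.
7. A. N. Kolmogorov, Two uniform limit theorems for sums of independent random variables. *Theory Probab. Appl.* 1 (1956).
8. H. Lam, J. Blanchet, D. Burch and M. Z. Bazant, Corrections to the central limit theorem for heavy-tailed probability densities. *J. Theoret. Probab.* 24 (2011).
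9. L. D. Meshalkin, On approximation of a multinomial distribution by infinitely divisible laws. *Teor. Veroyatnost. i Primenen.* 5 (1960), 114–124.
10. E. L. Presman, On a multidimensional version of the Kolmogorov uniform limit theorem. *Theory Probab. Appl.* 18 (1973), 378–384.
11. E. L. Presman, On the approximation of binomial distributions by means of infinitely divisible ones. *Theory Probab. Appl.* 28 (1984), 393–403.
12. T. Tao, Inverse theorems for sets and measures of polynomial growth. *Q. J. Math.* 68 (2017).
13. T. Tao and V. Vu, Inverse Littlewood–Offord theorems and the condition number of random discrete matrices. *Ann. of Math.* 169 (2009).
14. A. Yu. Zaitsev, Estimates for the closeness of successive convolutions of multidimensional symmetric distributions. *Probab. Theory Related Fields* 79 (1988), 175–200.
15. A. Yu. Zaitsev, An example of a distribution whose set of $n$-fold convolutions is uniformly separated from the set of infinitely divisible laws in the sense of the variation distance. *Theory Probab. Appl.* 36 (1991), 419–425.
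16. A. Yu. Zaitsev, Estimates of stability with respect to the number of summands for distributions of successive sums of independent identically distributed vectors, arXiv:2310.20283.
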